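\documentclass[11pt]{article}
\usepackage[letterpaper,margin=1in]{geometry}
\usepackage{amsmath,amsthm,amssymb}
\usepackage[ruled,vlined,linesnumbered]{algorithm2e}
\usepackage{hyperref}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{lemma}[theorem]{Lemma}
\theoremstyle{definition}
\newtheorem{Definition}[theorem]{Definition}

\newcommand{\NC}{\mathsf{NC}}
\newcommand{\had}{\operatorname{had}}
\newcommand{\tO}{\widetilde O}
\newcommand{\calC}{\mathcal C}
\newcommand{\calS}{\mathcal S}
\newcommand{\head}[1]{\par\vspace{.15cm}\noindent\textbf{#1\ \ }}

\title{\Large Disjoint Paths and Graph Minors in Polylogarithmic Parallel Time}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We give a deterministic parallel algorithm that, for every fixed $k$, solves the $k$ vertex-disjoint paths problem in undirected graphs in $O(\log^2 n)$ time with polynomial work. We also test for any fixed minor in $O(\log^2 n)$ time with near-linear work. Both problems, and hence all minor-closed graph properties, are in $\NC^2$. To our knowledge, membership in $\NC$ was previously known only for $k\le 2$ [Khuller, Mitchell and Vazirani, SICOMP'92] and for special minors.
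\end{abstract}

\section{Introduction}

A basic aim in the theory of parallel computation is to determine which polynomial-time problems can be solved much faster by many processors. A parallel algorithm is measured by its \emph{time}, the number of synchronous steps, and its \emph{work}, the total number of operations. The class $\NC$ consists of the problems solvable in polylogarithmic time with polynomial work. Its subclass $\NC^2$ consists of those with uniform circuits of polynomial size, bounded fan-in and depth $O(\log^2 n)$.

This paper concerns the two central algorithmic problems of graph minor theory. In the \emph{$k$-disjoint paths problem}, we are given an undirected graph $G$ with $n$ vertices and $m$ edges, and distinct vertices $s_1,t_1,\dots,s_k,t_k$. We must find vertex-disjoint paths joining $s_i$ to $t_i$ for all $i$, or report that there are none. In \emph{$F$-minor testing}, we must decide whether a fixed graph $F$ is a minor of $G$. By the Graph Minor Theorem~\cite{RS20}, every minor-closed property can be decided by finitely many minor tests.

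The sequential complexity of both problems has a long history. Robertson and Seymour~\cite{RS13} solved them in $O(n^3)$ time for fixed $k$ and $F$. Kawarabayashi, Kobayashi and Reed~\cite{KKR} reduced the time to $O(n^2)$, and Korhonen, Pilipczuk and Stamoulis~\cite{KPS} to $(n+m)^{1+o(1)}$. Recently, Cavallaro et al.~\cite{CGKTW} sharpened the structural bounds that govern the dependence on $k$. These algorithms repeatedly delete an irrelevant vertex. Whether a vertex is irrelevant depends on the earlier deletions, so the method does not directly give a parallel algorithm.

Much less is known in parallel. The case $k=1$ is graph connectivity, and Khuller, Mitchell and Vazirani~\cite{KMV} gave an $\NC$ algorithm for $k=2$. Among minor-closed properties, planarity~\cite{RR} and bounded treewidth~\cite{BH} have efficient parallel algorithms. Both can be decided in logarithmic space~\cite{AM,Rei,EJT}, as can embeddability in a fixed surface~\cite{EK}. The treewidth results yield $F$-minor tests for planar $F$. Eppstein and Vazirani~\cite{EV} decomposed, in $\NC$, the graphs that exclude a minor drawable with one crossing.

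A problem that looks similar asks for $k$ disjoint paths between one source and one sink. Khuller and Schieber~\cite{KS} solved it efficiently in parallel. That problem is a flow problem, however, and a flow does not control which endpoints are joined to which.

This leaves the question of whether the $k$-disjoint paths problem for $k\ge3$, and $F$-minor testing for general $F$, are in $\NC$. We show that they are. Throughout, hidden constants depend on $k$ or $F$, and $\tO$ hides a power of $\log n$ with an absolute exponent.

\begin{theorem}\label{thm:main}
For every fixed $k$, there is a deterministic algorithm that solves the $k$-disjoint paths problem, and returns the paths if they exist, in $O(\log^2 n)$ time and $\tO(n^4)$ work. The problem is in $\NC^2$.
\end{theorem}

\begin{theorem}\label{thm:minor}
For every fixed graph $F$, there is a deterministic algorithm for $F$-minor testing with $O(\log^2 n)$ time and $\tO(n+m)$ work. The problem is in $\NC^2$. The same bounds hold for the $k$-disjoint paths problem on $F$-minor-free graphs.
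\end{theorem}

Standard reductions (Appendix~\ref{app:red}) then give the following.

\begin{corollary}\label{cor:all}
The following problems are in $\NC^2$, and hence can be decided deterministically in $O(\log^2 n)$ space: $k$ edge-disjoint paths for fixed $k$; containment of a fixed graph as a topological minor or as a weak immersion; and every graph property that is closed under minors or under weak immersions.
\end{corollary}

For each $k$ or $F$, our algorithm uses a finite lookup table. We prove that the table exists and do not estimate its size. We leave open whether the problems are in logarithmic space, and whether the work in Theorem~\ref{thm:main} can be made near-linear.

\subsection{Techniques}

We build on the \emph{localization} scheme that Jin, Sun and Thorup~\cite{JST} use to maintain a small minimum cut. They partition the graph into clusters, replace each cluster by a terminal sparsifier~\cite{CDK,JS} for its boundary vertices, and repeat on the smaller graph. A solution is found inside one cluster of some level and is then traced back to the input. The scheme supports fast updates because the clusters of a level are handled independently. We use this independence for parallelism.

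We first describe the scheme for graphs that exclude a minor, and then reduce general graphs to that case.

\subsubsection{A Parallel Algorithm for Minor-Free Graphs via Localization}

\head{Terminal Pattern Sparsifier}
A sparsifier of a cluster must preserve disjoint paths and small minors, whatever lies outside the cluster. Baste, Sau and Thilikos~\cite{BST} proved, in their work on hitting minors in graphs of bounded treewidth, that a minor-free graph with $t$ boundary vertices has a replacement with $O(t)$ vertices that preserves small minors in this sense. Theirs is the closest earlier structural result. We follow the plan of their proof to obtain a version for rooted subdivisions (Theorem~\ref{thm:sparsifier}).

\head{Iterative Construction}
Our clusters have constant size, in place of the expanders used in~\cite{JST}. A large minor-free graph has linearly many disjoint sets of constant size that are much larger than their neighborhoods. We isolate a constant fraction of them by a two-coloring, find them by bounded local search, and sparsify all of them by table lookup. After $O(\log n)$ levels the graph has constant size. If a level fails to shrink the graph, the input has a large clique minor, which also answers a minor test.

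Constant-size replacement rules were used for bounded treewidth in~\cite{ACPS,BH}, and separators were combined with compressed certificates for planar graphs in~\cite{EGIS}.

\subsubsection{Retrieving the Paths From the Sparsifiers}

Moving a solution from a cluster to its sparsifier may change the solution outside the cluster. If the same happened in the reverse direction, we would have to undo the replacements one by one. Our definition is therefore asymmetric. Every partial solution in the sparsifier must occur in the original cluster with exactly the same connections. All replacements of a level can then be undone at once.

\subsubsection{Removing Clique Minors}

In a general graph, a large clique minor lies behind a separator of size at most $2k$, namely the set of endpoints. If the separator is as small as possible, the region behind it can be replaced by a clique on the separator~\cite{RS13}. The difficulty is that there may be many such regions, and they may overlap. Korhonen et al.~\cite{KPS} treat such regions sequentially by recursive understanding.

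We process the separator sizes $j=0,1,\dots,2k$ in increasing order. Once the smaller sizes have been dealt with, the intersection of two maximal regions has no large clique minor. We can then trim all regions at once so that they become disjoint and non-adjacent, without enlarging their separators. One parallel batch of minor tests and replacements thus suffices for each $j$. After $2k+1$ batches, the graph excludes a fixed minor.

\section{Preliminaries}\label{sec:prelim}

\head{Notation}
Graphs are finite, simple and undirected. For a vertex set $U$, let $N(U)$ be the set of vertices outside $U$ with a neighbor in $U$, and let $N[U]=U\cup N(U)$. Sets $U$ and $U'$ \emph{touch} if $U\cap N[U']\ne\emptyset$. A \emph{separation} is a pair $(V_0,V_1)$ of sets covering the vertices, with no edge between $V_0\setminus V_1$ and $V_1\setminus V_0$. Counting the contribution of each vertex gives the standard inequalities
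\begin{align}
|N(U\cap U')|+|N(U\cup U')|&\le |N(U)|+|N(U')|,\label{eq:sub}\\
|N(U\setminus N[U'])|+|N(U'\setminus N[U])|&\le |N(U)|+|N(U')|.\label{eq:posi}
\end{align}

\head{Minors and Patterns}
A \emph{model} of $F$ in $G$ consists of disjoint connected \emph{branch sets}, one for each vertex of $F$, such that adjacent vertices of $F$ have adjacent branch sets. We write $\had(U)$ for the largest $r$ such that $G[U]$ has a model of $K_r$.

A \emph{pattern} is a graph $Q$ some of whose vertices, the \emph{roots}, are vertices of $G$. A \emph{copy} of $Q$ is a subgraph of $G$ that is a subdivision of $Q$ in which every root represents itself. The vertices representing $V(Q)$ are its \emph{branch vertices}. If a copy exists, $G$ \emph{contains} $Q$.

The $k$-disjoint paths problem asks for a copy of a matching on $2k$ roots. Also, $F$ is a minor of $G$ if and only if $G$ contains a rootless pattern that has at most $2|V(F)|^2$ vertices and has $F$ as a minor. To see this, take one edge of the model for each edge of $F$, and join the ends of these edges by a minimal tree inside each branch set. The ends and the branching vertices of the trees serve as branch vertices.

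\begin{lemma}\label{lem:sparse}
For every $h$ there is an integer $d\ge1$ such that every $K_h$-minor-free graph $G$ with $n$ vertices has the following properties.
\begin{enumerate}
\item $G$ has at most $dn$ edges~\cite{Mad}.
\item For every $Y\subseteq V(G)$, the vertices outside $Y$ have at most $d(|Y|+1)$ distinct neighborhoods in $Y$~\cite{GHO}.
\item For every $\varepsilon>0$, one can delete at most $\varepsilon n$ vertices so that every component has at most $s$ vertices, where $s$ depends only on $h$ and $\varepsilon$ (by recursive use of the separator theorem of~\cite{AST}).
\end{enumerate}
\end{lemma}

\head{Parallel Primitives}
Our algorithms run on a CREW PRAM, and our circuits are logspace-uniform. Sorting, prefix sums and array lookups on $O(\log n)$-bit items take $O(\log n)$ time and near-linear work, and are in $\NC^1$.

Shortest paths in a digraph with costs in $\{-1,0,1\}$ and no negative cycle can be found by repeated min-plus squaring. This takes $O(\log^2n)$ time and $\tO(n^3)$ work, and is in $\NC^2$. For constant $j$, successive augmentations therefore find within the same bounds either $j$ disjoint paths between two vertex sets, of minimum total cost for given $0/1$ edge costs, or a separator of size less than $j$. We call this a \emph{flow computation}.

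\section{Review: Flat Walls and Combed Linkages}\label{sec:review}

We need two results from graph minor theory. They are used only to prove that small sparsifiers exist, and our algorithms never compute the objects in them.

An \emph{$r$-wall} is a subdivision of the hexagonal grid with $r$ horizontal and $r$ vertical paths. The first result combines the linear grid theorem~\cite{DH} with the Flat Wall Theorem~\cite{RS13,KTW}; see also~\cite{SST}. Appendix~\ref{app:flat} derives this wording from the usual one.

\begin{theorem}[\cite{DH,KTW}, rephrased]\label{thm:flat}
For every $h$ there are $a$ and $\kappa$ such that the following holds for all $r$. Let $H$ be a $K_h$-minor-free graph of treewidth at least $\kappa r$. Then there are a set $A$ of at most $a$ vertices, a separation $(V_0,V_1)$ of $H-A$, and a set $P$ with $V_0\cap V_1\subseteq P\subseteq V_1$, such that:
\begin{enumerate}
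\item Every component of $H[V_1\setminus P]$, called a \emph{flap}, has at most three neighbors in $P$, called its \emph{attachments}.
\item The graph $\Gamma$ obtained from $H[P]$ by making the attachments of each flap pairwise adjacent has a plane drawing with $V_0\cap V_1$ on the outer face.
\item $\Gamma$ has an $r$-wall as a subgraph.
\end{enumerate}
\end{theorem}

A \emph{railed annulus} in a plane graph consists of disjoint cycles, each drawn inside the previous one, and disjoint paths called \emph{rails}. Each rail runs from the first cycle to the last and meets every cycle in a subpath. A sufficiently large wall has a railed annulus with any prescribed numbers of cycles and rails. A \emph{linkage} is a set of vertex-disjoint paths.

\begin{theorem}[Golovach, Stamoulis and Thilikos~\cite{GST}, special case]\label{thm:comb}
For every $\lambda$ there are $\mu,q\ge1$ such that the following holds. Let $K$ be a plane graph that has a railed annulus with cycles $C_1,\dots,C_{2\mu+1}$ and $2q$ rails, and that is drawn in the closed annulus between $C_1$ and $C_{2\mu+1}$. Let $J=J_{\rm out}\cup K\cup J_{\rm in}$, where $J_{\rm out}$ and $J_{\rm in}$ are disjoint graphs that meet $K$ only in vertices of $C_1$ and of $C_{2\mu+1}$, respectively.

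For every linkage $L$ in $J$ with at most $\lambda$ paths and no end in $K$, there is a linkage $L'$ in $J$ with the same pairs of ends, such that all vertices and edges of $L'$ in the closed annulus between $C_\mu$ and $C_{\mu+2}$ belong to the first $q$ rails.
\end{theorem}

Paths with a single vertex may be allowed in $L$, since they can be deleted from $J$ beforehand.

\section{Terminal Pattern Sparsifier}\label{sec:sparsifier}

In this section we define our sparsifier and show that minor-free graphs have sparsifiers of size linear in the number of terminals.

\subsection{Definition and Basic Properties}

A \emph{piece} $(H,T)$ is a graph $H$ with a set $T\subseteq V(H)$ of \emph{terminals}. A \emph{context} for it is a graph $X$ with $V(X)\cap V(H)=T$. Non-terminal vertices are renamed when necessary, so pieces with the same terminals have the same contexts. An \emph{$\ell$-trace} of $(H,T)$ is a pattern contained in $H$ whose set of roots is $T$ and which has at most $\ell$ other vertices. We identify traces that differ only in the names of non-roots.

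\begin{lemma}\label{lem:glue}
Let $X$ be a context for $(H,T)$. Let $Q$ be a pattern with roots in $V(X)$ and at most $\ell$ non-roots, and let $M$ be a copy of $Q$ in $H\cup X$. Assign each edge of $M$ to one of $H$ and $X$ that contains it. Then the part of $M$ in $H$, together with $T$, is a copy of an $\ell$-trace. Exchanging this part for any copy of the same trace in a piece $(H',T)$, and dropping the terminals not in $M$, gives a copy of $Q$ in $H'\cup X$.
\end{lemma}

\begin{proof}
Cut $M$ at its branch vertices and its terminals. Each resulting path has all its edges assigned to $H$ or all assigned to $X$. These paths are the edges of a subdivision of $Q$, which is a simple graph. Those assigned to $H$ therefore define an $\ell$-trace. The exchange replaces them by internally disjoint paths with corresponding ends and with interiors outside $X$.
\end{proof}

\begin{Definition}
A piece $(H',T)$ is an \emph{$\ell$-sparsifier} of $(H,T)$ if the following conditions hold.
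\begin{itemize}
\item[(S1)] Every $\ell$-trace of $(H',T)$ is an $\ell$-trace of $(H,T)$.
\item[(S2)] For every context $X$ and every pattern $Q$ with at most $\ell$ vertices and roots in $V(X)$, if $H\cup X$ contains $Q$, then so does $H'\cup X$.
\end{itemize}
\end{Definition}

This relation is reflexive and transitive. By Lemma~\ref{lem:glue}, pieces with the same $\ell$-traces are $\ell$-sparsifiers of each other.

\begin{lemma}\label{lem:basic}
Let $(H',T)$ be an $\ell$-sparsifier of $(H,T)$, and let $X$ be a context.
\begin{enumerate}
\item $H\cup X$ and $H'\cup X$ contain the same patterns with at most $\ell$ vertices and roots in $V(X)$.
\item For every $T'\subseteq V(X)$, the piece $(H'\cup X,T')$ is an $\ell$-sparsifier of $(H\cup X,T')$.
\item If $\ell\ge2h^2$ and $H$ is $K_h$-minor-free, then so is $H'$.
\end{enumerate}
\end{lemma}

\begin{proof}
One direction of the first property is (S2). The other follows from (S1) and Lemma~\ref{lem:glue}. In the second property, (S1) follows in the same way. Condition (S2) holds because, for a context $X'$ of $(H\cup X,T')$, the graph $X\cup X'$ is a context of $(H,T)$. The third property is the first one for rootless patterns, with $X$ the edgeless graph on $T$.
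\end{proof}

\subsection{A Vertex That Is Irrelevant in Every Context}

The next lemma is an irrelevant vertex statement of the kind proved in~\cite{RS13,BST}. We need the vertex to be chosen before the context and the pattern, so we give a full proof.

\begin{lemma}\label{lem:irrelevant}
For all $h$ and $\ell$ there is $c_1$ such that the following holds. If $(H,T)$ is a $K_h$-minor-free piece of treewidth greater than $c_1\sqrt{|T|+1}$, then $(H-v,T)$ is an $\ell$-sparsifier of $(H,T)$ for some vertex $v\notin T$.
\end{lemma}

\begin{proof}
Condition (S1) holds for every $v\notin T$, so only (S2) needs proof. Take $a$ from Theorem~\ref{thm:flat}, let $\lambda=\ell^2+3a$, and take $\mu,q$ from Theorem~\ref{thm:comb}. Define
\[
\beta=\ell+a+3q,\qquad \nu_0=3\lambda+1,\qquad f=\nu_0(\ell+1)2^{\beta^2}\beta^2,\qquad \nu=\nu_0+3f+1.
\]

\head{Finding annuli away from the terminals}
Let $\rho$ be a sufficiently large constant, depending on $\nu,\mu$ and $q$. If $c_1$ is large enough, Theorem~\ref{thm:flat} applies with $r=\rho\lceil\sqrt{3|T|+2}\,\rceil$. Define the \emph{shadow} of a vertex $x$ to be $\{x\}$ if $x\in P$, the set of attachments of its flap if $x$ lies in a flap, and empty otherwise. The shadow of a set is the union of the shadows of its elements. The shadow of $T$ has at most $3|T|$ vertices.

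View the drawing of $\Gamma$ on the sphere, and choose a point in its outer face. The wall has $3|T|+2$ subwalls of order at least $\rho/2$ whose perimeters bound pairwise disjoint closed discs, each disc containing its subwall. One of these discs avoids both the chosen point and the shadow of $T$. Its interior contains no vertex of the outer face, and hence no vertex of $V_0$.

In that interior, take a railed annulus with $\nu(2\mu+1)$ cycles and $2q$ rails. Let $D$ be the closed disc bounded by its first cycle. Then
\begin{equation}\label{eq:clean}
\text{$T\cup V_0$ avoids $P\cap D$ and every flap with an attachment in $D$.}
\end{equation}
Consecutive groups of $2\mu+1$ cycles define disjoint closed annuli $\Delta_1,\dots,\Delta_\nu$, numbered from the outside in.

For each $i$ we now define a vertex $v_i$ and sets $R_i,B_i$, without reference to any context. Let $v_i$ be a vertex on both the middle cycle of $\Delta_i$ and the last rail. Let $I_i$ be the set of vertices of $P$ strictly inside this middle cycle. Each of the first $q$ rails has exactly one edge between the middle cycle and $I_i$. We call these $q$ edges the \emph{gates}.

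An \emph{$i$-flap} is a flap with an attachment in $\Delta_i$. An edge of $\Gamma$ is \emph{virtual} if both its ends are attachments of one $i$-flap, and we assign it to one such flap. Let $R_i^+$ be the union of $I_i$ and all flaps that have more than half of their attachments in $I_i$. Let $B_i$ consist of $A$, the ends of the gates, and the attachments of the flaps to which virtual gates are assigned. Put $R_i=R_i^+\setminus B_i$. Then $|B_i|\le a+3q$, and $R_i\cap T=\emptyset$ by~\eqref{eq:clean}.

\head{Rerouting in one annulus}
Let $X$ be a context and let $G=H\cup X$. Let $M$ be a copy in $G$ of a pattern $Q$ with at most $\ell$ vertices and roots in $V(X)$. Let $S$ consist of the branch vertices of $M$ and the vertices of $M$ in $A$. The vertices of $S$ and their neighbors in $M$ are \emph{critical}. There are at most $\lambda$ critical vertices. We say that $\Delta_i$ is \emph{free for $M$} if it avoids their shadow.

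\medskip\noindent\emph{Claim. If $\Delta_i$ is free for $M$, then $G-v_i$ has a copy $M'$ of $Q$ in which every edge with exactly one end in $R_i$ has its other end in $B_i$.}
\medskip

The graph $M-S$ is a linkage with at most $\lambda$ paths, and its ends are critical. Neither $\Delta_i$ nor any $i$-flap contains a critical vertex. Form $J$ from $G-A$ by deleting the $i$-flaps, adding the virtual edges, and deleting $S$. Replacing each passage through an $i$-flap by a virtual edge turns $M-S$ into a linkage $L$ in $J$ with the same ends.

Let $K$ be the part of $\Gamma$ drawn in $\Delta_i$. The attachments of a flap are pairwise adjacent in $\Gamma$, so each remaining flap has all its attachments on one side of $\Delta_i$. Together with~\eqref{eq:clean}, this shows that $J$ and $K$ satisfy the hypothesis of Theorem~\ref{thm:comb}. Let $L'$ be the resulting linkage. It avoids $v_i$. An edge of $\Gamma$ with exactly one end in $I_i$ is drawn between the middle cycle and the next one. Hence the only such edges in $L'$ are gates.

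An $i$-flap has at most three attachments. So the edges of $L'$ assigned to it, if there are any, form a subpath with one or two edges, which we call a \emph{segment}. Replace every segment by a path through its flap with the same ends. Different segments are edge-disjoint and use different flaps, so the result is a linkage in $G-A-S$. Adding back $S$ and the edges of $M$ incident with $S$ gives a copy $M'$ of $Q$ that avoids $v_i$.

It remains to show that every edge $e$ of $M'$ with exactly one end in $R_i^+$ has an end in $B_i$. This is clear if $e$ has an end in $A$. Otherwise, by~\eqref{eq:clean}, there are two cases.
\begin{itemize}
\item The edge $e$ joins the middle cycle to $I_i$. Then it has a non-critical end and is not incident with $S$. So it is an edge of $L'$, and hence a gate.
\item The edge $e$ joins a flap to one of its attachments, and the flap has attachments both in $I_i$ and outside $I_i$. The latter lie on the middle cycle, so this is an $i$-flap and $e$ comes from a segment. If both ends of the segment were in $I_i$, or both outside $I_i$, the majority rule would put the flap on the same side of $R_i^+$ as these ends. So the segment has exactly one end in $I_i$ and contains a gate. All attachments of the flap are then in $B_i$.
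\end{itemize}
This proves the claim.

\head{Choosing the vertex}
For $i\le\nu_0$, let $H_i$ be the graph on $R_i\cup B_i$ formed by the edges of $H[R_i\cup B_i]$ with an end in $R_i$. The piece $(H_i,B_i)$ has at most $(\ell+1)2^{\beta^2}$ different $\ell$-traces. Fix one copy of each. Let $W$ consist of the branch vertices of all fixed copies, for all $i\le\nu_0$, and their neighbors in these copies. Then $|W|\le f$, and $B_i\subseteq W$ for $i\le\nu_0$. Choose $i^*>\nu_0$ such that $\Delta_{i^*}$ avoids the shadow of $W$, and put $v=v_{i^*}$. This vertex depends only on $(H,T)$, and $v\notin T$ by~\eqref{eq:clean}.

Now let $X$, $Q$ and $M$ be arbitrary as above. Some $\Delta_i$ with $i\le\nu_0$ is free for $M$. The claim gives a copy $M'$ of $Q$ in $H_i\cup(G-R_i)$. By Lemma~\ref{lem:glue}, we can exchange its part in $H_i$ for the fixed copy of the same trace. Let $M''$ be the resulting copy of $Q$.

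Every critical vertex of $M''$ in $R_i\cup B_i$ belongs to $W$. Every other vertex lies outside $R_i^+$, and so its shadow avoids $\Delta_{i^*}$. Indeed, $P\cap\Delta_{i^*}\subseteq I_i$, and a flap with an attachment in $\Delta_{i^*}$ has all its attachments in $I_i$. Thus $\Delta_{i^*}$ is free for $M''$. A second application of the claim gives a copy of $Q$ in $G-v$.
\end{proof}

\subsection{The Size of the Sparsifier}

\begin{theorem}\label{thm:sparsifier}
For all $h$ and $\ell\ge2h^2$ there is an integer $c\ge1$ such that every $K_h$-minor-free piece $(H,T)$ has an $\ell$-sparsifier with at most $c(|T|+1)$ vertices.
\end{theorem}

\begin{proof}
Call a piece \emph{reduced} if it is $K_h$-minor-free and has no $\ell$-sparsifier with fewer vertices. A smallest $\ell$-sparsifier of $(H,T)$ is reduced, by transitivity and Lemma~\ref{lem:basic}(3). Let $g(t)$ be the largest number of non-terminals in a reduced piece with at most $t$ terminals. This number is finite: there are finitely many possible sets of traces, and reduced pieces with the same traces have the same number of vertices. It suffices to prove $g(t)=O(t+1)$.

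Consider a reduced piece $(H,T)$ with at most $t$ terminals, where $t\ge2$. By Lemma~\ref{lem:irrelevant}, its treewidth is at most $c_1\sqrt{t+1}$. So for a constant $\gamma$, it has a separation $(V_0,V_1)$ such that $S=V_0\cap V_1$ has at most $\sigma=\lfloor\gamma\sqrt t\rfloor$ vertices and each $V_i\setminus S$ has at most $2t/3$ terminals. By Lemma~\ref{lem:basic}(2), both pieces $(H[V_i],(T\cap V_i)\cup S)$ are reduced. Since $g$ is nondecreasing,
\[
g(t)\le\sigma+g(t_0+\sigma)+g(t_1+\sigma)
\]
for some integers $t_0,t_1\in[t/3,2t/3]$ with $t_0+t_1=t$.

Choose an integer $\tau\ge 2$ such that $\gamma\sqrt t\le t/4$ and $t-8\gamma\sqrt t\ge1$ for all $t\ge\tau/3$, and let $\alpha=\max\{1,g(\tau)\}$. We show by induction that $g(t)\le\alpha(t-8\gamma\sqrt t)$ for $t\ge\tau/3$. This is immediate for $t\le\tau$. For $t>\tau$, we have $\tau/3\le t_i+\sigma<t$ and $\sqrt{t_0}+\sqrt{t_1}\ge1.39\sqrt t$. Therefore
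\[
g(t)\le\sigma+\alpha\bigl(t+2\sigma-11\gamma\sqrt t\bigr)\le\alpha\bigl(t-8\gamma\sqrt t\bigr).\qedhere
\]
\end{proof}

\section{Sparsification Algorithms for Minor-Free Graphs}\label{sec:alg}

In this section, $h$ and $\ell\ge2h^2$ are fixed. The input is a graph $G$ with a set $Z$ of at most $\ell$ vertices that may be used as roots. Take $c$ from Theorem~\ref{thm:sparsifier} and $d$ from Lemma~\ref{lem:sparse}. Let $\varepsilon=1/(24cd^2)$, take $s$ from Lemma~\ref{lem:sparse}(3), and define
\[
\sigma=2ds/\varepsilon,\qquad b=c(\sigma+1)+s+\sigma,\qquad n_0=(\ell+1)/\varepsilon,\qquad \delta=\frac{1}{2^{b+3}b^2}.
\]
We write $n$ for the number of vertices of the input and $n'$ for that of the current level. At all levels, vertex names are strings of $\lceil\log_2 n\rceil$ bits.

\subsection{One-level Sparsification}

\subsubsection{Compressible Clusters}

A set $U\subseteq V(G)\setminus Z$ is \emph{compressible} if $|N[U]|\le b$, $|U|>c(|N(U)|+1)$, and every component of $G[U]$ has neighborhood exactly $N(U)$.

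\begin{lemma}\label{lem:many}
A $K_h$-minor-free graph $G$ with $n'\ge n_0$ vertices has at least $n'/(2b)$ disjoint compressible sets.
\end{lemma}

\begin{proof}
Let $Y$ consist of $Z$, the vertices of degree greater than $2d/\varepsilon$, and the set given by Lemma~\ref{lem:sparse}(3). Then $|Y|+1\le3\varepsilon n'$. Each component of $G-Y$ has at most $s$ vertices and at most $\sigma$ neighbors.

Let $\calS$ be the family of neighborhoods of these components. For each $S\in\calS$, contract one component with neighborhood $S$ to a vertex, and delete all other components. Lemma~\ref{lem:sparse}, applied to this minor, gives $|\calS|\le d(|Y|+1)$ and $\sum_{S\in\calS}|S|\le d(|Y|+|\calS|)$. Hence
\[
\sum_{S\in\calS}(|S|+1)\le3d^2(|Y|+1)\le9d^2\varepsilon n'.
\]
For each $S$, greedily collect the components with neighborhood $S$ into sets $U$ with $c(|S|+1)<|U|\le c(|S|+1)+s$. These sets are compressible, and at most $c(|S|+1)$ vertices are left over. Including $Y$, at most $3\varepsilon n'+9cd^2\varepsilon n'\le n'/2$ vertices are uncovered. Each set has at most $b$ vertices, and the bound follows.
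\end{proof}

\subsubsection{Subroutine: Isolating Clusters}

We isolate clusters by random separation~\cite{CCC}, derandomized by universal hashing~\cite{CW}.

\begin{lemma}\label{lem:color}
There is an explicit list of $O(\log^3n)$ red/blue colorings of the vertex names with the following property. For all disjoint sets $U,S$ with $|U|+|S|\le b$, at least a $2^{-b-1}$ fraction of the colorings make $U$ red and $S$ blue.
\end{lemma}

\begin{proof}
Let $p$ be the least prime that is at least $2b^2\lceil\log_2n\rceil$. Regard a name $v$ as a polynomial over $\mathbb F_p$ whose coefficients are its bits. For $x,y,z\in\mathbb F_p$ with $y\neq0$, hash $v$ to $((y\,v(x)+z)\bmod p)\bmod 2b^2$. Two names collide with probability at most $\lceil\log_2n\rceil/p+1/(2b^2)\le1/b^2$. So at least half of the hash functions are injective on $U\cup S$. Compose every hash function with every coloring of the $2b^2$ hash values.
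\end{proof}

\subsubsection{The One-level Algorithm}

For a vertex set $U$, let $H_U$ be the graph on $N[U]$ formed by the edges with an end in $U$. The algorithm has a table that lists, for every piece with at most $b^2+b$ vertices, an $\ell$-sparsifier with the fewest vertices. For each $\ell$-trace of that sparsifier, the table also lists a copy of the trace in the original piece, which exists by (S1). The table is finite and depends only on $h$ and $\ell$.

\begin{algorithm}[htb]
\caption{One-level Sparsification}\label{alg:one}
\KwIn{a graph $G$ with $n'$ vertices and at most $dn'$ edges, and a set $Z$}
\For{each coloring of Lemma~\ref{lem:color}, in parallel}{
Recolor $Z$ blue\;
Find the components $C$ of the red subgraph with $|N[C]|\le b$\;
Group these components by $N(C)$\;
Cut each group into lists of $b$ components, the last possibly shorter, and call the union of each list a \emph{cluster}\;
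For each cluster $U$, replace $(H_U,N(U))$ by its sparsifier from the table\;
}
\Return a resulting graph $G'$ with the fewest vertices\;
\end{algorithm}

\begin{lemma}\label{lem:one}
Algorithm~\ref{alg:one} runs in $O(\log n)$ time and $\tO(n)$ work, and in $\NC^1$. Its output has the following properties.
\begin{enumerate}
\item $G$ and $G'$ contain the same patterns with at most $\ell$ vertices and roots in $Z$. A copy in $G'$ can be turned into a copy in $G$ within the same bounds.
\item If $G$ is $K_h$-minor-free and $n'\ge n_0$, then $G'$ has at most $(1-\delta)n'$ vertices.
\end{enumerate}
\end{lemma}

\begin{proof}
The clusters of one coloring avoid $Z$ and do not touch each other. Replacing one of them therefore leaves the pieces of the others unchanged, and Lemma~\ref{lem:basic}(1) applies to the replacements one after another.

Given a copy in $G'$, assign each of its edges to one new piece containing it or to the rest of the graph. In each new piece, read off the trace and exchange its copy for the one in the table, as in Lemma~\ref{lem:glue}. An exchange does not affect the part of the copy assigned to any other piece. So all exchanges can be made at once.

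For the second property, take the compressible sets of Lemma~\ref{lem:many}. Call such a set $U$ \emph{isolated} if $U$ is red and $N(U)$ is blue. By Lemma~\ref{lem:color}, some coloring isolates at least $2^{-b-1}n'/(2b)$ of them. The components of an isolated set $U$ all belong to the group of $N(U)$.

Suppose that the group of $S$ includes $r\ge1$ isolated sets. If it has at most $b$ components, then $r\le b$, and it forms one cluster with more than $c(|S|+1)$ vertices. Otherwise it yields at least $r/(2b)$ full lists, each with at least $b>c(|S|+1)$ vertices. In both cases, at least $r/(2b)$ clusters lose a vertex by Theorem~\ref{thm:sparsifier}. No cluster gains vertices. Summing over the groups gives a loss of at least $\delta n'$.

For the complexity, each red vertex searches its red component and stops as soon as it has seen more than $b$ vertices of either color. This takes a constant number of lookups. The other steps, including the removal of duplicate edges, use a constant number of sorts, prefix sums and lookups. New vertices reuse the names of the deleted vertices of their cluster. The colorings depend only on $n$ and can be built into the circuit.
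\end{proof}

\subsection{Multi-level Sparsification and Proof of Theorem~\ref{thm:minor}}

\begin{lemma}\label{lem:multi}
There is an algorithm with $O(\log^2n)$ time and $\tO(n+m)$ work, also implementable in $\NC^2$, that does one of the following. It correctly reports that $G$ has a $K_h$ minor, or it finds a copy of every pattern with at most $\ell$ vertices and roots in $Z$ that $G$ contains.
\end{lemma}

\begin{proof}
Let $G^{(0)}=G$. While $G^{(i)}$ has $n'\ge n_0$ vertices, compute $G^{(i+1)}$ by Algorithm~\ref{alg:one}. Stop and report a $K_h$ minor if $G^{(i)}$ has more than $dn'$ edges, or if $G^{(i+1)}$ has more than $(1-\delta)n'$ vertices. In either case $G^{(i)}$ has a $K_h$ minor, by Lemma~\ref{lem:sparse}(1) or Lemma~\ref{lem:one}(2). This minor is witnessed by a rootless pattern with at most $2h^2\le\ell$ vertices, so $G$ has a $K_h$ minor as well.

Otherwise, after $O(\log n)$ levels, fewer than $n_0$ vertices remain. There are only constantly many patterns. Find their copies by exhaustive search and trace them back through the levels by Lemma~\ref{lem:one}(1). Each level takes $O(\log n)$ time, and $O(\log n)$ circuit depth, in each direction.
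\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:minor}]
Apply Lemma~\ref{lem:multi} with $h=|V(F)|+1$, $\ell=2h^2$ and $Z=\emptyset$. If it reports a $K_h$ minor, then $F$ is a minor of $G$. Otherwise the patterns it finds determine the answer. For disjoint paths, let $Z$ be the set of endpoints and let $\ell=\max\{2h^2,2k\}$. An $F$-minor-free input never causes a report, so the algorithm finds the paths if they exist.
\end{proof}

\begin{corollary}\label{cor:model}
If a fixed graph $F$ is a minor of $G$, then a model can be found in $O(\log^2n)$ time and $\tO(n^3)$ work, and in $\NC^2$.
\end{corollary}

\begin{proof}
Order the vertices, and test the subgraphs induced by all prefixes in parallel. The shortest prefix with an $F$ minor is $K_{|V(F)|+1}$-minor-free, because deleting its last vertex leaves an $F$-minor-free graph. On this prefix, Lemma~\ref{lem:multi} returns a copy of a pattern that has $F$ as a minor. Take a model of $F$ in the pattern, and add the interior of each subdivided edge that it uses to the branch set of one end.
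\end{proof}

\section{Disjoint Paths in General Graphs}\label{sec:general}

Let $Z=\{s_1,t_1,\dots,s_k,t_k\}$. We transform $G$ into a minor-free graph in $2k+1$ phases, and measure progress as follows.

\begin{Definition}
For integers $j\ge0$ and $p\ge1$, the graph $G$ is \emph{$(j,p)$-tame} if every set $U\subseteq V(G)\setminus Z$ with $\had(U)\ge p$ satisfies $|N(U)|\ge j$.
\end{Definition}

Every graph is $(0,1)$-tame. A $(2k+1,p)$-tame graph satisfies $\had(V(G)\setminus Z)<p$, and so it is $K_{p+2k}$-minor-free.

\subsection{Subroutine: Rooting a Clique Minor}

Robertson and Seymour~\cite{RS13} showed how to route through a clique minor that cannot be cut off by a small separator. Their proof contracts edges one at a time. With a larger clique, a constant number of flow computations suffices.

\begin{lemma}\label{lem:root}
Let $G$ be $(j,p)$-tame, and let $U\subseteq V(G)\setminus Z$ satisfy $|N(U)|=j$. Given a model of $K_{j^2+j+p}$ in $G[U]$, a constant number of flow and shortest path computations find a model of $K_j$ in $G[N[U]]$ in which every branch set contains exactly one vertex of $N(U)$.
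\end{lemma}

\begin{proof}
We may assume $j\ge1$. Let $S=N(U)$ and $J=G[N[U]]$. In every branch set, choose a spanning tree and a vertex called its \emph{center}. Tree edges have cost $0$, and all other edges have cost $1$. Initially all branch sets are \emph{unused}. For $i=1,\dots,j$, compute a minimum cost linkage $L_i$ of $j$ paths in $J$ from $S$ to centers of unused branch sets. The $j$ branch sets whose centers are ends of $L_i$ form \emph{group $i$} and become used.

We first check that $L_i$ exists. If not, by Menger's theorem some set $Y$ with $|Y|<j$ separates $S$ from the unused centers in $J$. At least $p$ unused branch sets avoid $Y$. They lie in one component $U'$ of $J-Y$, and this component avoids $S$. Then $U'\subseteq U$, $N_G(U')\subseteq Y$ and $\had(U')\ge p$, contradicting tameness.

Next, $L_i$ avoids every branch set $B$ that is still unused after step $i$. Otherwise, let $u$ be a vertex of $L_i$ in $B$ that is closest to the center of $B$ in its tree. The path through $u$ ends outside $B$, so it uses an edge of cost $1$ after $u$. Replacing its part after $u$ by the tree path to the center gives a cheaper linkage, a contradiction.

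Finally, contract $j$ of the branch sets that were never used to vertices $z_1,\dots,z_j$. All $L_i$ survive in the contracted graph. A set $Y$ of fewer than $j$ vertices misses some $z_l$. It also misses all branch sets of some group $i$, and some path of $L_i$. That path ends in a branch set of group $i$, which is adjacent to $z_l$. Hence $Y$ does not separate $S$ from $\{z_1,\dots,z_j\}$. One more flow computation finds $j$ disjoint paths between these two sets. Undoing the contractions turns the paths into the required branch sets.
\end{proof}

\subsection{One Phase}

Fix $j$. A \emph{chip} is a nonempty connected set $C\subseteq V(G)\setminus Z$ with $|N(C)|\le j$. The term and the following overlap bound are adapted from Cygan et al.~\cite{CLPPS}.

\begin{lemma}\label{lem:chips}
Each vertex lies in at most $4^j$ inclusion-maximal chips, and each maximal chip touches at most $j4^j$ others. All maximal chips can be listed in $O(\log^2n)$ time and $\tO(n^4)$ work, and in $\NC^2$.
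\end{lemma}

\begin{proof}
Add a new vertex $z$ adjacent to all of $Z$, and let $v\in V(G)\setminus Z$. After deleting a $v$--$z$ separator of size at most $j$, the component of $v$ is a chip. So if $C$ is a maximal chip containing $v$, then $N(C)$ is an \emph{important} $v$--$z$ separator: it is inclusion-minimal, and no separator of at most its size leaves $v$ a component that strictly contains $C$.

There are at most $4^j$ important separators of size at most $j$. They are listed by a search tree of depth $O(j)$ with binary branching, where each node computes a flow of value at most $j+1$ and reachability in its residual graph~\cite[Chapter~8]{CFK}. We run this search for all $v$ in parallel, and discard duplicates and non-maximal chips.

If a maximal chip $C'\ne C$ touches $C$, then $C'$ meets $N(C)$, because it is connected and not contained in $C$. This gives the bound $j4^j$.
\end{proof}

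Suppose that $G$ is $(j,p)$-tame, and let
\[
r=j^2+j+p,\qquad w=j^24^j,\qquad p'=r+w+j.
\]
Algorithm~\ref{alg:phase} performs one phase. Its trimming step is analyzed by uncrossing, as in the study of isolating vertex cuts~\cite{LNPSY}.

\begin{algorithm}[htb]
\caption{One Phase of Clique Removal}\label{alg:phase}
\KwIn{a $(j,p)$-tame graph $G$}
$\calC\gets$ the maximal chips $C$ with $\had(C)\ge r+w$, found by Lemma~\ref{lem:chips} and Theorem~\ref{thm:minor}\;
\For{each $C\in\calC$, in parallel}{
$C^*\gets C\setminus\bigcup_{C'\in\calC\setminus\{C\}}N[C']$\;
Find a model of $K_r$ in $G[C^*]$ by Corollary~\ref{cor:model}\;
Find a model of $K_j$ rooted at $N(C^*)$ by Lemma~\ref{lem:root}\;
}
\Return the graph $G'$ obtained by deleting every $C^*$ and making every $N(C^*)$ a clique\;
\end{algorithm}

By their definition, the sets $C^*$ do not touch each other. The next lemma shows that the models required by the algorithm exist.

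\begin{lemma}\label{lem:trim}
For every $C\in\calC$, every model of $K_{r+w}$ in $G[C]$ has at least $r$ branch sets inside $C^*$. Moreover, $|N(C^*)|=j$.
\end{lemma}

\begin{proof}
Let $C'\in\calC\setminus\{C\}$. We claim that $\had(C\cap C')<p$. Otherwise, tameness gives $|N(C\cap C')|\ge j$, and~\eqref{eq:sub} gives $|N(C\cup C')|\le j$. Since $C\cap C'\neq\emptyset$, the union $C\cup C'$ would be a chip, contradicting maximality.

Let $Y$ be the union of $N(C')$ over all $C'\in\calC\setminus\{C\}$ that touch $C$. By Lemma~\ref{lem:chips}, $|Y|\le w$. In a model of $K_{r+w}$ in $G[C]$, at least $r\ge p$ branch sets avoid $Y$, and their union is connected. If this union met some $C'\in\calC\setminus\{C\}$, it would lie inside $C'$, since it avoids $N(C')$. That contradicts the claim. So the union lies in $C^*$, which proves the first statement.

In particular, $\had(C^*)\ge p$ for all $C\in\calC$, and hence $|N(C^*)|\ge j$. For the reverse inequality, start with $U=C$ and subtract the sets $N[C']$ one at a time. Suppose that $|N(U)|\le j$ before $N[C']$ is subtracted. Since $U\subseteq C$, the set $C'\setminus N[U]$ contains $(C')^*$, so it has at least $j$ neighbors by tameness. Inequality~\eqref{eq:posi} now gives $|N(U\setminus N[C'])|\le j$. By induction, $|N(C^*)|\le j$.
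\end{proof}

\begin{lemma}\label{lem:phase}
Algorithm~\ref{alg:phase} runs in $O(\log^2n)$ time and $\tO(n^4)$ work, and in $\NC^2$. Its output has the following properties.
\begin{enumerate}
\item The required disjoint paths exist in $G'$ if and only if they exist in $G$. A solution in $G'$ can be turned into a solution in $G$ within the same bounds.
\item $G'$ is $(j+1,p')$-tame.
\end{enumerate}
\end{lemma}

\begin{proof}
There are $O(n)$ maximal chips. They are processed in parallel, each in $O(\log^2n)$ time and $\tO(n^3)$ work, by a constant number of $\NC^2$ subroutines.

Given a solution in $G$, replace each passage through a set $C^*$ by an edge of the clique on $N(C^*)$. This gives a solution in $G'$. For the converse, let $x\in V(G')$. Define $B(x)$ as the union of $\{x\}$ and the branch sets containing $x$ in the rooted models. The sets $B(x)$ form a model of $G'$ in $G$, and $B(x)$ meets $C^*$ only if $x\in N(C^*)$. For each path of a solution in $G'$, the union of the sets $B(x)$ along it is connected in $G$. These $k$ unions are disjoint, and one shortest path computation in each gives a solution in $G$.

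For the second property, suppose that $U\subseteq V(G')\setminus Z$ has at most $j$ neighbors in $G'$ and that $G'[U]$ has a model of $K_{p'}$. By passing to a component, assume that $G'[U]$ is connected. Let $\widehat U$ be the union of $U$ and all sets $C^*$ with $N(C^*)\cap U\ne\emptyset$. Each $N(C^*)$ is a clique in $G'$, so $N_G(\widehat U)\subseteq N_{G'}(U)$.

The union of the sets $B(x)$ for $x\in U$ is connected, and hence lies in one component of $G[\widehat U]$. This component is a chip with a $K_{p'}$ minor, so it is contained in some $C\in\calC$. In the model in $G'[U]$, discard the at most $j$ branch sets that meet $N(C^*)$. In the others, replace each vertex $x$ by $B(x)$. We obtain a model of $K_{r+w}$ in $G[C\setminus C^*]$, contradicting Lemma~\ref{lem:trim}.
\end{proof}

\subsection{Returning the Paths and Proof of Theorem~\ref{thm:main}}

\begin{proof}[Proof of Theorem~\ref{thm:main}]
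The input is $(0,1)$-tame. Run Algorithm~\ref{alg:phase} for $j=0,1,\dots,2k$, each time on the output of the previous phase. By Lemma~\ref{lem:phase}, the final graph is an equivalent instance and is $(2k+1,p)$-tame for some $p$ that depends only on $k$. It is therefore $K_{p+2k}$-minor-free, and Theorem~\ref{thm:minor} solves the problem on it. If the paths exist, Lemma~\ref{lem:phase}(1) carries them back through the phases.

The computation has a constant number of stages. Each is in $\NC^2$ and takes $O(\log^2n)$ time and $\tO(n^4)$ work.
\end{proof}

\appendix

\section{The Form of the Flat Wall Theorem}\label{app:flat}

We derive Theorem~\ref{thm:flat} from the published statements. By~\cite{DH}, a $K_h$-minor-free graph of treewidth $t$ has a wall of order $\Omega_h(t)$. By~\cite{KTW}, a wall of order $O_h(r')$ in such a graph $H$ yields a set $A$ of $O_h(1)$ vertices and an $r'$-wall $W$ that is flat in $H-A$.

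Flatness provides a separation $(V_0,V_1)$ of $H-A$ with $V(W)\subseteq V_1$. The set $V_0\cap V_1$ contains the pegs of $W$, and so it contains a vertex of every horizontal path. Moreover, a sequence of reductions turns $H[V_1]$ into a graph drawn in a disc with $V_0\cap V_1$ on the boundary. Each reduction deletes a set that avoids $V_0\cap V_1$ and is separated from the rest by at most three vertices, and makes those vertices pairwise adjacent.

Let $P$ be the set of surviving vertices. By induction on the reductions, the neighborhood in $H[V_1]$ of each component of the deleted vertices is a clique of size at most three in the current graph. Thus $\Gamma$ is a subgraph of the final graph, which gives the first two properties.

For the third property, consider the unions of one horizontal and one vertical path of $W$. Each union meets $P$ in a nonempty set that is connected in $\Gamma$. Any two unions intersect. If they intersect in a flap, then both contain an attachment of that flap. Their intersections with $P$ therefore touch in $\Gamma$ and form a bramble. A set of fewer than $r'$ vertices misses some horizontal path and some vertical path, so $\Gamma$ has treewidth at least $r'-1$. Since $\Gamma$ is planar, it has an $r$-wall when $r'$ is a sufficiently large constant multiple of $r$.

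\section{Reductions for Corollary~\ref{cor:all}}\label{app:red}

For edge-disjoint paths, attach a new pendant edge to each of the $2k$ endpoints. Then ask for vertex-disjoint paths between the corresponding vertices of the line graph.

For a topological minor or a weak immersion of $F$, try all injections of $V(F)$ into $V(G)$ in parallel. For an immersion, what remains is an edge-disjoint paths problem with $|E(F)|$ pairs. For a topological minor, subdivide every edge of $G$, and replace the image of each $x\in V(F)$ by $\deg_F(x)$ vertices with the same neighborhood. What remains is a vertex-disjoint paths problem with $|E(F)|$ pairs.

A property closed under minors or under weak immersions has finitely many minimal obstructions~\cite{RS20,RS23}, and we test for all of them. The space bound follows from $\NC^2\subseteq\mathsf{DSPACE}(\log^2n)$~\cite{Bor}.

\end{document}
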